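\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sS}{\mathsf S}
\newcommand{\sV}{\mathsf V}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[The ionization rate of hydrogen]
{The sharp ionization rate of the hydrogen atom in a high-frequency electric field}
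\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which the hydrogen atom is ionized by a linearly
polarized monochromatic field of any strength, provided the frequency is high
enough. Every state spends a finite total time near the nucleus. For compactly
supported $H^2$ data, the part of that time which comes after the moment $T$ is
$O(T^{-2/3})$, and the exponent is attained. This is the mean form of the
$t^{-5/3}$ law that was known for compactly supported radial forcing and
finitely many angular momenta. The main step is a bound for the Floquet
resolvent which is uniform at the threshold, where the Rydberg levels
accumulate.
\end{abstract}

\maketitle

\section{Introduction}

An electron bound to a nucleus and exposed to monochromatic light is described,
in the dipole approximation, by the equation
\begin{equation}\label{eq:Schr}
i\partial_t\psi=\Big(-\Delta-\frac{Z}{|x|}+Fx_1\sin\omega t\Big)\psi,\qquad
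\psi(0)=f\in L^2(\R^3).
\end{equation}
In this paper we ask how quickly the electron leaves, as measured by
\[
P_R(t)=\int_{|x|<R}|\psi(t,x)|^2\,dx .
\]
For localized time-periodic potentials the generic answer is $t^{-3}$
\cite{GJY}. The Coulomb tail suggests a slower law. A localized state puts weight
about $N^{-3}$ on the $N$th level, whose orbital period is about $N^3$, and the
electron absorbs photons mainly while it passes the nucleus. The levels with
$N>t^{1/3}$ are therefore still occupied at time $t$. Their total weight is
$t^{-2/3}$, and the rate at which they return is $t^{-5/3}$. Arguments of this
kind are familiar from the study of the Kepler map \cite{BGS,HBS}. They leave
out the states of large angular momentum, which keep away from the nucleus and
survive for arbitrarily many periods. We prove that the prediction is
nevertheless correct at high frequency.

\begin{theorem}\label{thm:main}
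There is an absolute constant $\omega_0$ with the following property. Suppose
$Z>0$, $F\ne0$, $\omega\ge\omega_0\max(Z^2,|F|^{2/3})$, and $R\ge\omega^{-1/2}$.
\begin{enumerate}
\item[(i)] For every $f\in L^2(\R^3)$,
\[
\int_{-\infty}^\infty P_R(t)\,dt\le C\|f\|_2^2 .
\]
\item[(ii)] If $f\in H^2(\R^3)$ is supported in $|x|\le R$, then
\[
\int_T^\infty P_R(t)\,dt\le CT^{-2/3}\|f\|_{H^2}^2,\qquad T\ge1 .
\]
\item[(iii)] There is a smooth $f$ supported in $|x|\le R$ for which
\[
\int_T^\infty P_R(t)\,dt\ge cT^{-2/3},\qquad T\ge1 .
\]
\end{enumerate}
The positive constants $C$ and $c$ depend on $Z,F,\omega$ and $R$.
\end{theorem}

\begin{remark}
No spectral projection appears, and nothing is assumed about eigenvalues,
resonances, or the angular momentum of the data.
\end{remark}

\begin{remark}
The theorem does not treat low frequencies, and it gives the decay law in the
mean rather than at each time. The eigenfunctions of the unperturbed atom are
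covered by (i) but not by (ii).
\end{remark}

\begin{corollary}
The data in {\rm(ii)} for which $\int_T^\infty P_R\,dt=o(T^{-2/3})$ form a
proper closed subspace. For the data in {\rm(iii)} there is $\Lambda>1$ so that
the average of $P_R$ over $[T,\Lambda T]$ is comparable to $T^{-5/3}$.
\end{corollary}
\begin{proof}
The subspace is closed by (ii) and proper by (iii). For the second statement,
subtract (ii) at time $\Lambda T$ from (iii) at time $T$.
\end{proof}

The closest earlier result is due to Costin, Lebowitz and Tanveer \cite{CLT}.
They replace the dipole term by a compactly supported radial forcing
$2\Omega(|x|)\sin(\omega t-\theta)$, of any size and frequency, and obtain the
rate $t^{-5/3}$ for compactly supported data with finitely many spherical
harmonics. Their forcing conserves angular momentum, so only finitely many
Rydberg series take part. In \eqref{eq:Schr} all of the series with a given
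magnetic quantum number are coupled. For the dipole field itself, Yajima
\cite{Y} showed how an individual level turns into a resonance, and M\o ller and
Skibsted \cite{MS} proved a limiting absorption principle away from thresholds
and eigenvalues. The rate of ionization is decided at the threshold, and we know
of no earlier rate for \eqref{eq:Schr}.

We use several established devices. The passage from the resolvent to the
solution by Plancherel's identity in the quasi-energy, and the cancellation of
threshold singularities by an orthogonality condition on the data, are as in
Goldberg \cite{Go}. We also use complex deformation in momentum space
\cite{Sig}, the Kramers--Henneberger frame \cite{He}, and the splitting of the
Coulomb resolvent that underlies quantum defect theory \cite{Se}. The new
ingredient is a decomposition of the data into two parts, one orthogonal to all
outgoing Rydberg resonances and the other to all incoming ones. It bounds the
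resolvent without locating any resonance.

\smallskip
The proof begins with a change of scale that makes $\omega=1$. This replaces $Z$
by $Z\omega^{-1/2}$, which we again call $Z$, and $F$ by
$\alpha=F\omega^{-3/2}$. The hypotheses become $0<Z,|\alpha|\le\eps_0$ and
$R\ge1$. Put $p=-i\nabla$ and
$\psi=\exp(i\alpha x_1\cos t-i\alpha^2\int_0^t\cos^2t'\,dt')\,u$. Then
\[
i\partial_tu=H(t)u,\qquad H(t)=H+2\alpha p_1\cos t,\qquad H=-\Delta-Z/|x| .
\]
Let $U(t,t')$ be the propagator, which preserves $H^2$. Let
$\cH=L^2(\T\times\R^3)$, where $\T=\R/2\pi\mathbb Z$ has total mass one. The
Floquet Hamiltonian $K=-i\partial_t+H(t)$ is essentially self-adjoint on
$H^2$-valued trigonometric polynomials, and
\begin{equation}\label{eq:Howland}
(e^{-i\sigma K}\Psi)(t)=U(t,t-\sigma)\Psi(t-\sigma);
\end{equation}
see \cite{Ho,Y}. Its resolvent $\cR(z)=(K-z)^{-1}$ satisfies
$\cR(z+1)=e^{it}\cR(z)e^{-it}$. Write $1_R$ for the indicator function of
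$|x|\le R$. Part (i) will follow from a uniform bound for $1_R\cR(z)1_R$, and
part (ii) from the fact that its boundary values have one third of a derivative
in the $L^2$ sense.

From now on $C$ and $c$ are absolute constants, $C_R$ may depend on $R$, and the
symbol $\les$ allows dependence on $Z,\alpha$ and $R$. Three small absolute
constants are chosen in the order $\delta_1,\delta,\eps_0$. Resolvents at real
energies are boundary values from above.

\section{Resolvents, Contours, and Division}

In this section we solve $(K-z)\varphi=g$ holomorphically across $z=0$, at the
price of an explicit error term. Expand the spatial Fourier transform of an
element of $\cH$ as $\sum e^{-int}f_{n\ell m}(\rho)Y_{\ell m}$, with
$\rho=|\xi|$ and polar axis $\xi_1$. We call $n$ the channel. Since $m$ is
conserved, we fix it and let $\ell\ge|m|$. No constant will depend on $m$. In
these coordinates
\[
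K=\rho^2-n-\sV,\qquad \sV=Z\sC-\alpha\sD,
\]
where
\[
(\sD f)_{n\ell}=\rho\sum_\pm\big(c_\ell f_{n\pm1,\ell-1}
+c_{\ell+1}f_{n\pm1,\ell+1}\big),\qquad
c_\ell^2=\frac{\ell^2-m^2}{4\ell^2-1}.
\]
We have $c_{|m|}=0$, and for $\ell>|m|$,
\begin{equation}\label{eq:c}
(2\ell+1)^{-1}\le c_\ell^2\le1,\qquad \tfrac45\le c_{\ell+1}^2/c_\ell^2\le4 .
\end{equation}
The operator $\sC$ represents multiplication by $|x|^{-1}$. Its kernel is
$(2\pi^2)^{-1}|\xi-\xi'|^{-2}$, and the expansion of this kernel in Legendre
functions gives, on the $\ell$th partial wave,
\begin{equation}\label{eq:C}
\sC f(\rho)=\frac1\pi\int_0^\rho\Big(\frac\sigma\rho\Big)^{\ell+2}
q_\ell\Big(\frac\sigma\rho\Big)f(\sigma)\,d\sigma
+\frac1\pi\int_\rho^\infty\Big(\frac\rho\sigma\Big)^{\ell}
q_\ell\Big(\frac\rho\sigma\Big)f(\sigma)\,d\sigma .
\end{equation}
Here
\[
q_\ell(x)=x^{-\ell-1}Q_\ell\Big(\frac{x+x^{-1}}2\Big)
=\int_0^1\frac{v^\ell\,dv}{\sqrt{(1-v)(1-vx^2)}} .
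\]
Put $\mu_\ell=q_\ell(0)$. Then $\mu_\ell$ is comparable to $\la\ell\ra^{-1/2}$,
and
\begin{equation}\label{eq:mu}
\mu_{\ell-1}-\mu_\ell=\frac{\mu_\ell}{2\ell},\qquad
|q_\ell(x)|\le q_\ell(|x|)\le\frac{\mu_\ell}{\sqrt{1-|x|^2}}\quad(|x|<1).
\end{equation}

Let $\rho_0=\sqrt{3/2}$. Fix a smooth $\theta:[0,\infty)\to[0,\frac1{10}]$ which
vanishes precisely on $[0,\frac12]\cup\{\rho_0\}$ and equals $1/\varrho$ for
large $\varrho$. The contour $\Gamma=\{\varrho e^{-i\theta(\varrho)}\}$ passes
below each of the points $1,\sqrt2,\sqrt3,\dots$. Since it is parametrized by
modulus, \eqref{eq:C} makes sense along $\Gamma$. Let $\D=\{|\rho|<\frac14\}$.
If $\delta_1\le\frac1{32}$ is small and $|z|<\delta_1$, then
\begin{equation}\label{eq:denominator}
|\rho^2-n-z|\ge c\la\rho\ra\big\la|\rho|-\sqrt{\max(n,0)}\big\ra,
\qquad\rho\in\Gamma\cup\D,
\end{equation}
unless $n=0$ and $\rho\in\D$.

The $\ell$th partial wave will be a function $f$ on $\Gamma\cup\D$. We write it
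as $\rho^\ell\tilde f(y)$ with $y=\rho^2$, and require $\tilde f$ to be
holomorphic in $|y|<\frac1{16}$. Set
\[
\|f\|_{\ell,j}=\sup_{\Gamma\cup\D}\frac{\la\rho\ra^j|f(\rho)|}{w_\ell(\rho)},
\qquad w_\ell(\rho)=\min(1,|\rho|/\rho_*)^\ell .
\]
We take $\rho_*=\rho_0$ except on one occasion, when $\rho_*=2\rho_0$. The space
$X$ has the norm $(\sum_{n,\ell}\|f_{n\ell}\|_{\ell,1}^2)^{1/2}$. Inside $\D$
the operator $\sC$ is defined by
\begin{equation}\label{eq:Abel}
\widetilde{\sC f}(y)=\frac1{2\pi}\int_0^1\frac{v^\ell\,dv}{\sqrt{1-v}}
\int_{vy}^\infty\frac{\tilde f(y')\,dy'}{\sqrt{y'-vy}} .
\end{equation}
The inner path runs straight to $\frac1{16}$ and then follows the image of
$\Gamma$. For $y>0$, Fubini's theorem turns \eqref{eq:Abel} into \eqref{eq:C}.

Fix a smooth cutoff $0\le\chi(\rho)\le1$, equal to $1$ for $|\rho|\le\frac14$
and to $0$ for $|\rho|\ge\frac12$. Define the vectors
\[
e_{0\ell}=\chi(\rho)(\rho/\rho_0)^\ell\ \text{ in channel }0,\qquad
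e_{1\ell}=1_{|\rho|<\rho_0}(\rho/\rho_0)^\ell\ \text{ in channel }1,
\]
both in the $\ell$th partial wave. Write $e_ja=\sum a_\ell e_{j\ell}$ for a
square summable sequence $a$. Division by the free symbol, with remainder, is
given by
\[
(\beta f)_\ell=\rho_0^\ell\,\tilde f_{0\ell}(z),\qquad
\sS f=\frac{f-e_0\beta f}{\rho^2-n-z}.
\]

\begin{lemma}\label{lem:letters}
The operators $\sS$ and $\beta$ are holomorphic in $|z|<\delta_1$, and
\begin{gather*}
\|(\sS f)_{n\ell}\|_{\ell,2}\le C\|f_{n\ell}\|_{\ell,1},\qquad
|(\beta f)_\ell|\le C(\rho_0/\rho_*)^\ell\|f_{0\ell}\|_{\ell,1},\\
\|\sC f_{n\ell}\|_{\ell,1}\le C\mu_\ell\|f_{n\ell}\|_{\ell,2},\qquad
\|(\sD f)_{n\ell}\|_{\ell,1}\le Cc_{\ell+1}
\sum_{\pm,\pm}\|f_{n\pm1,\ell\pm1}\|_{\ell\pm1,2}.
\end{gather*}
\end{lemma}
\begin{proof}
The first line follows from \eqref{eq:denominator} and the maximum principle in
$|y|<\frac1{16}$. For $\sD$, use \eqref{eq:c} and
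$|\rho|w_{\ell\pm1}\le C\la\rho\ra w_\ell$.

For $\sC$ on $\Gamma$, let $x$ be the smaller of $|\sigma/\rho|$ and
$|\rho/\sigma|$. Then $x^\ell w_\ell(\sigma)\le w_\ell(\rho)$. By \eqref{eq:mu}
it remains to observe that
\[
\int_0^{|\rho|}\frac{x^2\la\sigma\ra^{-2}\,d|\sigma|}{\sqrt{1-x^2}}
+\int_{|\rho|}^\infty\frac{\la\sigma\ra^{-2}\,d|\sigma|}{\sqrt{1-x^2}}
\le C\la\rho\ra^{-1}.
\]
Inside $\D$, insert
$|\tilde f(y')|\le C\rho_*^{-\ell}\la y'\ra^{-1}\|f\|_{\ell,2}$ into
\eqref{eq:Abel}. The result is holomorphic in $y$ and has the required bound.
\end{proof}

Suppose $g\in\cH$ is supported in $|x|\le R$. Each $\rho g_{n\ell}(\rho)$ is
then an entire function of exponential type $R$, square integrable on $\R$. The
Paley--Wiener theorem controls its $L^2$ and $L^\infty$ norms along any of our
contours, and its size on $|\rho|=\rho_*$. Since $g_{n\ell}$ vanishes to order
$\ell$ at the origin, the Schwarz lemma gives $\|g\|_X\le C_R\|g\|$ for either
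choice of $\rho_*$.

Call a vector \emph{admissible} if it has the form $g+e_0a+e_1a'$ with $g$ as
above. Let $\|\cdot\|_*$ be the larger of its $X$ norms for $\Gamma$ and for the
reflected contour $\overline\Gamma$. By Lemma~\ref{lem:letters},
$\|\sV\sS\|_{X\to X}\le\frac12$. For admissible $g$ and $h$ we may therefore set
$\Phi=(1-\sV\sS)^{-1}g$ and
\[
b^+(z)g=\beta\Phi,\qquad
A^+(z;g,h)=\sum_{n,\ell}\int_\Gamma(\sS\Phi)_{n\ell}(\rho)\,
\overline{h_{n\ell}(\bar\rho)}\,\rho^2\,d\rho .
\]
Define $b^-$ and $A^-$ in the same way using $\overline\Gamma$.

\begin{proposition}\label{prop:division}
The functions $b^\pm$ and $A^\pm$ are holomorphic in $|z|<\delta_1$. They satisfy
$b^\pm e_0=I$, $\|b^\pm g\|\le C\|g\|_*$ and $|A^\pm|\le C\|g\|_*\|h\|_*$. If
$\pm\im z>0$, then
\begin{equation}\label{eq:division}
\big\la\cR(z)\big(g-e_0b^\pm(z)g\big),h\big\ra=A^\pm(z;g,h).
\end{equation}
If $g$ is supported in $|x|\le R$, then
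$|(b^\pm g)_\ell|\le C_R2^{-\ell}\|g\|$.
\end{proposition}
\begin{proof}
Take the upper sign. We have $b^+e_0=I$ because $\sS e_0=0$. The bound for $A^+$
holds because $\int_\Gamma|\rho^2-n-z|^{-1}|d\rho|\le C$ uniformly in $n$, by
\eqref{eq:denominator}, once $\D$ is omitted in channel $0$. The last statement
is obtained by taking $\rho_*=2\rho_0$.

By construction $\varphi=\sS\Phi$ solves $(K-z)\varphi=g-e_0b^+g$ along
$\Gamma$. To return to the real axis, we may assume that $g$ and $h$ have
finitely many components. Compress $K$ to the channels $|n|\le J$. The compressed
operators converge to $K$ on a core, hence in the strong resolvent sense, and the
Neumann series converge term by term. So it suffices to prove
\eqref{eq:division} for fixed $J$ and $z$.

The compressed operator is self-adjoint with domain $H^2$ for all real $\alpha$
and $Z$. Both sides of \eqref{eq:division} are therefore real analytic in the
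square $|\alpha|,|Z|\le\eps_0$, and we need only compare Taylor coefficients at
the origin.

Let $\Omega$ be the region between $\Gamma$ and the positive axis. Consider
functions on $\overline\Omega\cup\Gamma\cup\D$ that are bounded, holomorphic
inside $\Omega$, and continuous up to its boundary except at $\rho_0$. The class
of such functions contains the admissible vectors. It is preserved by $\sS$,
which gains two powers of $\rho$ at infinity, because $\im\rho^2\le0<\im z$ in
$\Omega$. On those functions that are $O(\rho^{-2})$ it is also preserved by
$\sD$ and $\sC$, with output $O(\rho^{-1})$. Indeed, by Cauchy's theorem
\eqref{eq:C} may be evaluated along any curve of increasing modulus in
$\overline\Omega\cup\Gamma$ that passes through $\rho$.

Each Taylor coefficient of $\varphi$ thus extends across $\Omega$ and is
$O(\rho^{-3})$. On the real axis these extensions belong to $H^1(\R^3)$, and they
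solve the recursion that determines the Taylor coefficients of
$\cR(z)(g-e_0b^+g)$. Moving the integral in $A^+$ to the real axis completes the
proof.
\end{proof}

No remainder is needed if the free symbol has no zeros. One way to remove the
zero at threshold is to raise the energy of slow electrons. Let
$\iota:L^2(\R^3)\to\cH$ be the inclusion of constant functions of $t$, and put
\[
\mathsf T=e^{-2i\alpha p_1\sin t},\qquad \jmath=\mathsf T\iota,\qquad
K_1=K+\jmath\chi^2\jmath^*,\qquad \cR_1(z)=(K_1-z)^{-1},
\]
where $\chi$ now denotes $\chi(|p|)$. A vector is \emph{slow} if its Fourier
transform is supported in $|\xi|\le\frac12$.

\begin{lemma}\label{lem:regular}
{\rm(a)} The operator $1_R\cR(z)1_R$ continues holomorphically from above to a
neighborhood of $[\delta/2,1-\delta/2]$.

{\rm(b)} Suppose each of $g,h$ is slow or is supported in $|x|\le1$. Then
$\la\cR_1(z)g,h\ra$ continues holomorphically from either half-plane to
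$|z|<\delta_1$, with the bound $C\|g\|\|h\|$.
\end{lemma}
\begin{proof}
Work in $L^2(|\rho|^2|d\rho|)$ along a contour. By \eqref{eq:mu} the kernel of
$\sC$ is dominated by the real one, so Hardy's inequality gives
$\|\sV f\|\le C\eps_0\|\rho f\|$. For (a), replace $\theta$ by a strictly positive
function with the same behavior at infinity. Then
$|\rho^2-n-z|\ge c(\delta)\la\rho\ra$ for all $n$, and the Neumann series
converges. It is identified with the resolvent exactly as in
Proposition~\ref{prop:division}.

For (b), use $\Gamma$ or $\overline\Gamma$, along which slow vectors are
unchanged. The same argument proves the claim for $K+\iota\chi^2\iota^*$, because
$|\rho^2+\chi^2-z|\ge c\la\rho\ra$. The difference
$\jmath\chi^2\jmath^*-\iota\chi^2\iota^*$ is self-adjoint, has slow range, and has
norm $O(\alpha)$. A second Neumann series accounts for it.
\end{proof}

\section{Estimates near the Threshold}

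Proposition~\ref{prop:division} reduces the study of $\cR(z)$ near $z=0$ to the
scalar functions
\[
M_{\ell\ell'}(z)=\la\cR(z)e_{0\ell},e_{0\ell'}\ra .
\]
We first show that they are bounded, and then estimate their oscillation.

The condition $b^+g=0$ says that $g$ excites none of the outgoing Rydberg
resonances, and $b^-g=0$ says the same of the incoming ones. The next lemma shows
that these two conditions are independent. It is the only place where
$\alpha\ne0$ is used.

\begin{lemma}\label{lem:jump}
Let $E\in[-2\delta,2\delta]$. For each $\ell$ there is a sequence $a$ with
$\|a\|\les\la\ell\ra$ such that $(b^-(E)-b^+(E))e_1a$ is the $\ell$th unit vector.
\end{lemma}
\begin{proof}
Expand $b^\pm e_1=\sum_k\beta(\sV\sS)^ke_1$ into words in the two letters
$\sC\sS$ and $\sD\sS$. A word without $\sD$ stays in channel $1$ and contributes
nothing. A word without $\sC$ is computed entirely inside $\D$, so it contributes
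equally to $b^+$ and $b^-$.

Let $\mathsf L$ be the diagonal matrix $(\mu_\ell c_{\ell+1})^{-1}$. Each of the
weights $1$, $\mu_\ell^{-1}$, $c_{\ell+1}^{-1}$, $(\mu_\ell c_{\ell+1})^{-1}$
changes by a bounded factor when $\ell$ changes by one. By
Lemma~\ref{lem:letters}, both letters are bounded on the corresponding weighted
versions of $X$. In addition $\sC\sS$ gains a factor $\mu_\ell$, and $\sD\sS$
gains a factor $c_{\ell+1}$. A word of length $k$ containing both letters
therefore has norm at most $C^k$ after multiplication by $\mathsf L$. The words
are holomorphic in $|z|<\delta_1$ with the same bounds. It follows that
\begin{equation}\label{eq:jump}
\mathsf L\big(b^-(E)-b^+(E)\big)e_1
=\alpha Z\big(\mathsf L\mathsf M+O(\eps_0+\delta)\big),
\end{equation}
where $\mathsf M$ is the difference between the values of
$\beta(\sC\sS\sD\sS+\sD\sS\sC\sS)e_1$ on $\Gamma$ and on $\overline\Gamma$, taken
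at $z=0$.

The two contours meet at $\rho_0$, beyond which $e_1$ vanishes, and before that
they enclose the single pole $y=1$. By \eqref{eq:Abel},
\[
\widetilde{\sC f}(0)=\frac{\mu_\ell}{2\pi}\int_0^\infty\tilde f(y)y^{-1/2}\,dy,
\]
so the difference of its two values is $i\mu_\ell$ times the residue of
$\tilde f$ at $y=1$. Start from $\sS e_{1\ell}$, for which
$\tilde f=\rho_0^{-\ell}(y-1)^{-1}$. The first word contributes
$i\rho_0c_{\ell+1}\mu_{\ell+1}$ to row $\ell+1$ and
$i\rho_0^{-1}c_\ell\mu_{\ell-1}$ to row $\ell-1$. The second contributes
$-i\rho_0c_{\ell+1}\mu_\ell$ to row $\ell+1$. It contributes nothing to row
$\ell-1$, because lowering $\ell$ multiplies $\tilde f$ by $y$. By \eqref{eq:mu},
\[
(\mathsf L\mathsf Ma)_\ell=\frac i{\rho_0}
\Big(a_{\ell+1}-\frac{\rho_0^2\,c_\ell}{2\ell\,c_{\ell+1}}\,a_{\ell-1}\Big),
\]
with the second term absent when $\ell=|m|$. Its coefficient is at most
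$3\sqrt5/8<1$ by \eqref{eq:c}. Thus $\mathsf L\mathsf M$ has a right inverse of
norm at most $C$, and the same holds for the bracket in \eqref{eq:jump}. Finally,
$(\mu_\ell c_{\ell+1})^{-1}\le C\la\ell\ra$.
\end{proof}

\begin{proposition}\label{prop:bounded}
If $|\re z|\le2\delta$ and $0<\im z\le\delta$, then
$|M_{\ell\ell'}(z)|\les\la\ell\ra\la\ell'\ra$.
\end{proposition}
\begin{proof}
Write $z=E+i\eps$ and take $a$ from Lemma~\ref{lem:jump}. The vectors
\[
h^-=e_0b^-(E)e_1a-e_1a,\qquad h^+=e_{0\ell}-h^-
\]
satisfy $b^-(E)h^-=0$ and $b^+(E)h^+=0$. Correct them to
\[
k^+=h^+-e_0b^+(z)h^+,\qquad k^-=h^--e_0b^-(\bar z)h^- .
\]
Then $b^+(z)k^+=0$, $b^-(\bar z)k^-=0$ and $\|k^\pm\|_*\les\la\ell\ra$. Also
$k=k^++k^-$ differs from $e_{0\ell}$ by $\les\eps\la\ell\ra$ in $\cH$. Construct
$k'$ from $e_{0\ell'}$ in the same way. Since $\|\cR(z)\|\le\eps^{-1}$, it is
enough to estimate $\la\cR(z)k,k'\ra$.

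By \eqref{eq:division}, for every admissible $h$,
\begin{equation}\label{eq:halves}
|\la\cR(z)k^+,h\ra|+|\la\cR(\bar z)k^-,h\ra|\les\la\ell\ra\|h\|_* .
\end{equation}
Self-adjointness gives
$\eps\|\cR(z)h\|^2=\eps\|\cR(\bar z)h\|^2=\im\la\cR(z)h,h\ra$. Taking $h=k^\pm$
in \eqref{eq:halves}, we get $\eps\|\cR(\bar z)k^\pm\|^2\les\la\ell\ra^2$, and
likewise $\eps\|\cR(\bar z)k'\|^2\les\la\ell'\ra^2$. All three terms of
\[
\la\cR(z)k,k'\ra=\la\cR(z)k^+,k'\ra+\la\cR(\bar z)k^-,k'\ra
+2i\eps\la\cR(\bar z)k^-,\cR(\bar z)k'\ra
\]
are now under control.
\end{proof}

To measure oscillation we compare $\cR(z)$ with the Coulomb resolvent
$G(z)=(H-z)^{-1}$. Fix $s=1.45$ and put
\[
\cQ(z)=\la x\ra^{-s}\big(1+\chi G(z)\chi\big)\la x\ra^{-s}.
\]
Parametrize energies by $z=-Z^2/4\nu^2$, $\re\nu>0$. The eigenvalues $E_N$ of $H$
correspond to $\nu=N\ge1$. Let $\Pi_N$ be the spectral projection at $E_N$, and
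$\phi_N$ the normalized radial eigenfunction with $\phi_N(0)>0$. The following
facts about the unperturbed atom are proved in the last section.

\begin{lemma}\label{lem:Coulomb}
Let $0<Z\le1$.
\begin{enumerate}
\item[(a)] $\|\cQ(E)\|\le C$ for $E\le-Z^2$.
\item[(b)] In the disc $|\zeta|\le\frac34$, where $\zeta=\nu-N$, we have
$\cQ=\cQ_N(\zeta)+\cP_N/\zeta$ with $\cQ_N$ holomorphic and $\|\cQ_N\|\le C$. The
residue is
\[
\cP_N=-2N^3Z^{-2}\la x\ra^{-s}\chi\Pi_N\chi\la x\ra^{-s},
\]
and $\|\cP_N1_{\ell\ge L}\|\le CZ^{0.9}\la L\ra^{-2.8}$ for all $L\ge0$.
\item[(c)] $\cQ$ is norm continuous up to $(0,\infty)$ from above. If
$0<E\le E'\le2E\le1$, then $\|\cQ(E)\|\le C$ and
\[
\|\cQ(E')-\cQ(E)\|\le C\big((E'-E)E^{-3/2}\big)^{0.4}.
\]
\item[(d)] $\phi_N(0)^2=Z^3/8\pi N^3$ and
$|\phi_N(x)-\phi_N(0)|\le CZ\la x\ra^2\phi_N(0)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:Schur}
Let each of $g,h$ be one of the $e_{0\ell}$ or a unit vector supported in
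$|x|\le1$. For $|z|<4\delta$ and $\im z>0$,
\begin{equation}\label{eq:Schur}
\la\cR(z)g,h\ra=\la\cR_1(z)g,h\ra
+\big\la(1-\cQ\cB)^{-1}\cQ\,u_g^+(z),\,u_h^-(\bar z)\big\ra
\end{equation}
wherever $1-\cQ\cB$ is invertible. The operator $\cB(z)$ and the vectors
$u_g^\pm(z)$ are holomorphic in $|z|<4\delta$, and $u_g^\pm$ is linear in $g$.
They satisfy
\[
\|\cB\|\le CZ^{0.99},\qquad \|u_g^\pm-u_g^0\|\le CZ^{0.99},\qquad
\|u_g^0\|\le C,
\]
where $u_g^0(z)=\la x\ra^s\chi(p^2+\chi^2-z)^{-1}\jmath^*g$.
\end{lemma}
\begin{proof}
Let $G_1(z)=(H+\chi^2-z)^{-1}$. The symbol $(\xi^2+\chi^2-z)^{-1}$ is smooth for
$|z|<\delta_1$. By Hardy's inequality and a Neumann series, $G_1$ maps
$\la x\ra^\sigma L^2$ to $\la x\ra^\sigma H^2$ for $|\sigma|\le2$. In this norm it
differs from $(p^2+\chi^2-z)^{-1}$ by $O(Z)$.

Put $\cN=\chi\jmath^*\cR_1\jmath\chi$ and $\cN_0=\chi G_1\chi$. For nonreal $z$
the resolvent identity gives
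\[
\cR=\cR_1+\cR_1\jmath\chi(1-\cN)^{-1}\chi\jmath^*\cR_1,\qquad
(1-\cN_0)^{-1}=1+\chi G\chi .
\]
This yields \eqref{eq:Schur} with $\cB=\la x\ra^s(\cN-\cN_0)\la x\ra^s$, and with
$u_g^\pm$ the continuation of $\la x\ra^s\chi\jmath^*\cR_1g$ from $\pm\im z>0$. We
must establish the bounds. Without the weights, Lemma~\ref{lem:regular} already
bounds these objects in $|z|<\delta_1$.

Conjugation by $\mathsf T$ removes the field and moves the nucleus. Precisely,
$\mathsf T^*K\mathsf T=-i\partial_t+H+W$, where
\[
W(t,x)=Z|x|^{-1}-Z|x+(2\alpha\sin t,0,0)|^{-1}.
\]
The displacement has mean zero, so the time average $\overline W$ decays one
power faster than $W$. By Hardy's inequality,
\[
\|\la x\ra^2W\phi\|+\|\la x\ra^3\overline W\phi\|\le CZ\|\phi\|_{H^1}.
\]
With $Y(z)=\mathsf TW\iota G_1(z)$ we have $\cR_1\jmath=\jmath G_1-\cR_1Y$. Hence
\[
\jmath^*\cR_1=G_1\jmath^*-Y(\bar z)^*\cR_1,\qquad
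\jmath^*\cR_1\jmath=G_1-G_1\overline WG_1+Y(\bar z)^*\cR_1Y(z).
\]
Since $\|Y\la x\ra^{3/2}\|\le CZ$, it follows that
\[
\|\la x\ra^{3/2}(\cN-\cN_0)\la x\ra^{3/2}\|\le CZ/\im z,\qquad \im z>0 .
\]

Now interpolate in the region $\{|z|<\delta_1,\ \im z<8\delta\}$. For small
$\delta$, the straight part of its boundary has harmonic measure at least $0.99$
from each point of $|z|<4\delta$. Let $I_j$ be the indicator function of
$2^j\le\la x\ra<2^{j+1}$. The two-constants theorem gives
\[
\|I_j(\cN-\cN_0)I_k\|\le C\big(Z2^{-3(j+k)/2}\big)^{0.99},\qquad|z|<4\delta .
\]
As $\frac32\cdot0.99>s$, summation bounds $\cB$. The same argument applies to
$\chi\jmath^*\cR_1g-\chi(p^2+\chi^2-z)^{-1}\jmath^*g$, because
$\|\la x\ra^2g\|\le C$ for the vectors in question.
\end{proof}

\begin{proposition}\label{prop:oscillation}
For $0<\eps\le\delta$,
\[
\int_{-\delta}^\delta|M_{\ell\ell'}(E+\eps)-M_{\ell\ell'}(E)|^2\,dE
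\les\la\ell\ra^2\la\ell'\ra^2\eps^{2/3}.
\]
\end{proposition}
\begin{proof}
Using Proposition~\ref{prop:bounded}, divide $M_{\ell\ell'}$ by a multiple of
$\la\ell\ra\la\ell'\ra$ to obtain a function $M$ with $|M|\le1$ near the real
axis. The interval $|E|\le2\eps^{2/3}$ contributes $O(\eps^{2/3})$.

Above this interval, \eqref{eq:Schur} and Lemma~\ref{lem:Coulomb}(c) give
$|M(E+\eps)-M(E)|\les(\eps E^{-3/2})^{0.4}$. The square of this bound has integral
$O(\eps^{2/3})$ over $E\ge\eps^{2/3}$. On $[-\delta,-Z^2]$ the derivative of $M$
is $\les1$ by Lemma~\ref{lem:Coulomb}(a).

It remains to treat the shells $|\nu-N|\le\frac12$ with $N\le\eps^{-1/3}$. We claim
that for $0<\eta\le\frac14$, uniformly in $N$,
\begin{equation}\label{eq:variation}
\text{the total variation of $M$ on }\{\zeta\in\R:\eta\le|\zeta|\le\tfrac12\}
\text{ is }\les\eta^{-3/7}.
\end{equation}
As in Spijker's lemma for rational functions \cite{Sp}, the idea is to count how
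often each value is taken.

Let $L=\lceil\eta^{-1/2.8}\rceil$. On the annulus $\eta/2<|\zeta|<\frac34$ the
operator $\cQ'=\cQ_N+\cP_N1_{\ell\ge L}/\zeta$ has norm at most $C$. Therefore
\[
1-\cQ\cB=(1-\cQ'\cB)(1-\mathcal T),\qquad
\mathcal T=\zeta^{-1}(1-\cQ'\cB)^{-1}\cP_N1_{\ell<L}\cB .
\]
Because $m$ is fixed, $\mathcal T$ has rank at most $L$, and
$\|\mathcal T\|\le1/(4|\zeta|)$. The determinant $d=\det(1-\mathcal T)$ satisfies
$|d(\frac12)|\ge2^{-L}$. Both $|d|$ and $\|d(1-\mathcal T)^{-1}\|$ are at most
$(1+\|\mathcal T\|)^L\le\eta^{-L}$. By \eqref{eq:Schur}, $dM$ extends
holomorphically to the annulus, with $|dM|\les\eta^{-L-1}$. The function $M$ has
no real poles, being bounded above the axis.

Write $d^*(\zeta)=\overline{d(\bar\zeta)}$, and similarly $M^*$. For
$\gamma\in[-1,1]$, the real solutions of $\re M=\gamma$ are zeros of the
holomorphic function
\[
\Xi=dd^*\big(\tfrac12(M+M^*)-\gamma\big).
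\]
We have $|\Xi|\les\eta^{-2L-1}$ and
$|\Xi(\frac12)|\ge4^{-L}|\re M(\frac12)-\gamma|$. The Green function of the
annulus with pole at $\frac12$ is at least $c$ on $|\zeta|=\frac12$. By the
maximum principle it is at least $c/\log(1/\eta)$ on
$\eta\le|\zeta|\le\frac12$. The Poisson--Jensen inequality then bounds the number
of zeros in this set by a constant times
\[
\log\frac1\eta\,\Big(L\log\frac1\eta+\log\frac2{|\re M(\frac12)-\gamma|}\Big).
\]
The integral of the number of solutions over $\gamma$ is the variation of $\re M$,
which is thus $\les L\log^2(1/\eta)\les\eta^{-3/7}$. The imaginary part is treated
alike, proving \eqref{eq:variation}.

Take $\eta=\eta_N=\frac14(\eps N^3)^{0.7}$. The energies with $|\nu-N|<\eta_N$ form
an interval of length $\les\eta_NN^{-3}$. Those $E$ for which $[E,E+\eps]$ meets
one of these intervals contribute at most their measure. The other $E$ in the
shells contribute at most a constant times $\eps$ times the variation. The total is
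\[
\les\eps^{2/3}+\sum_{N\le\eps^{-1/3}}
\big(\eta_NN^{-3}+\eps+\eps\eta_N^{-3/7}\big)
\les\eps^{2/3}+\eps^{0.7}\sum_{N\le\eps^{-1/3}}N^{-0.9}\les\eps^{2/3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $g$ and $h$ be supported in $|x|\le R$, with the same value of $m$. Applying
\eqref{eq:division} once with each sign gives, for $|z|<\delta_1$ and $\im z>0$,
\begin{align*}
\la\cR(z)g,h\ra={}&A^+(z;g,h)+\overline{A^-(\bar z;h,e_0b^+(z)g)}\\
&+\sum_{\ell,\ell'}(b^+(z)g)_\ell\,\overline{(b^-(\bar z)h)_{\ell'}}\,
M_{\ell\ell'}(z).
\end{align*}
The first two terms are bounded holomorphic forms in the whole disc, uniformly in
$m$. The coefficient of $M_{\ell\ell'}$ is a holomorphic form of norm at most
$C_R2^{-\ell-\ell'}$. This factor absorbs the powers of $\ell$ and $\ell'$ in
Propositions~\ref{prop:bounded} and~\ref{prop:oscillation}, as well as the sum over
$|m|\le\ell$. Lemma~\ref{lem:regular}(a) covers the rest of a period, and we
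conclude that
\begin{gather}
\sup_{\im z\ne0}\|1_R\cR(z)1_R\|\les1,\label{eq:LAP}\\
\int_{-\delta}^{1-\delta}\|1_R(\cR(E+\eps)-\cR(E))1_R\|^2\,dE\les\eps^{2/3},
\qquad0<\eps\le1.\label{eq:Besov}
\end{gather}

Kato's smoothing theorem \cite{Ka} turns \eqref{eq:LAP} into
$\int\|1_Re^{-i\sigma K}\Psi\|^2d\sigma\les\|\Psi\|^2$. Choose $\Psi(t)=u(t)$ for
$0\le t<2\pi$. By \eqref{eq:Howland} this is statement (i).

Now suppose that $u(0)=f\in H^2$ is supported in $|x|\le R$. The change of gauge
preserves this class. Fix a smooth $\vartheta(t)$ with $\vartheta(0)=1$ and
$\vartheta=0$ for $t\ge1$. For $t\ge0$ the function $v=u-\vartheta f$ has zero
initial data and solves
\[
(i\partial_t-H(t))v=g,\qquad g=-i\vartheta'f+\vartheta H(t)f .
\]
The source is supported in $[0,1]\times\{|x|\le R\}$ and has norm
$\les\|f\|_{H^2}$. Identify $\T$ with $[0,2\pi)$ and put
$v_j=1_Rv(\cdot+2\pi j)\in\cH$. Duhamel's formula and \eqref{eq:Howland} give
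\[
\Theta(z):=\sum_{j\ge0}e^{2\pi ijz}v_j=-e^{-izt}1_R\cR(z)e^{izt}g,\qquad\im z>0 .
\]
By \eqref{eq:LAP}, \eqref{eq:Besov} and Plancherel's identity,
\[
\sum_j|e^{2\pi ij\eps}-1|^2\|v_j\|^2
=\int_{-\delta}^{1-\delta}\|\Theta(E+\eps)-\Theta(E)\|^2dE\les\eps^{2/3}\|g\|^2 .
\]
With $\eps=1/4J$ this bounds the sum of $\|v_j\|^2$ over $J\le j\le2J$. Dyadic
summation gives
\begin{equation}\label{eq:tail}
\sum_{j\ge J}\|v_j\|^2\les J^{-2/3}\|g\|^2 ,
\end{equation}
and together with (i) this is statement (ii).

For (iii) it is enough to take $R=1$. Fix once and for all a smooth radial $f$
supported in the unit ball, with $\int f=1$. Then $\|g\|\le C$ and
$\iint g\,dx\,dt=i+O(Z)$. Consider
\[
M(z)=\la\cR(z)e^{izt}g,e^{i\bar zt}g\ra=-\sum_je^{2\pi ijz}\gamma_j,\qquad
\gamma_j=\la v_j,g\ra .
\]
Formula \eqref{eq:Schur} continues $M$ holomorphically to each annulus
$\frac14<|\nu-N|<\frac34$, with a bound independent of $N$. We show that its
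integral around the annulus is not small. We have
\[
(1-\cQ\cB)^{-1}\cQ=(1-\cQ_N\cB)^{-1}\cQ_N
+\zeta^{-1}(1-\cQ\cB)^{-1}\cP_N(1-\cB\cQ_N)^{-1},
\]
and the first term on the right is holomorphic in the disc. In the second, replace
both inverses by $1$ and the vectors $u^\pm$ by $u^0$. The error is
$O(Z^{0.99}\|\cP_N\|)=O(Z^{1.89})$. Hence
\[
\frac1{2\pi i}\oint_{|\zeta|=1/2}M\,d\zeta
=-2N^3Z^{-2}\|\Pi_N\phi\|^2+O(Z^{1.89}),
\]
where $\phi=\chi^2(p^2+\chi^2-E_N)^{-1}\jmath^*(e^{iE_Nt}g)$. The function $\phi$
has uniformly bounded Schwartz seminorms, and $\int\phi=i/2\pi+O(Z)$. By
Lemma~\ref{lem:Coulomb}(d), $|\la\phi,\phi_N\ra|^2\ge cZ^3N^{-3}$. So the contour
integral has modulus at least $cZ$ for every $N$.

By Montel's theorem, the integral of $|M'|^2$ over the disc
$|\zeta-\frac i2|<\frac18$ is bounded below uniformly in $N$. Otherwise a
subsequence would converge to a constant on the annulus, and the contour integrals
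would tend to zero. This integral is conformally invariant. In the $z$ plane the
discs are disjoint, and the $N$th one lies in $|\re z|<\frac12$,
$\im z\ge cZ^2N^{-3}$. For small $\eps$ we conclude that
\[
\pi\sum_jj|\gamma_j|^2e^{-4\pi j\eps}
=\iint_{|\re z|<\frac12,\ \im z>\eps}|M'(z)|^2\,dA\gtrsim\eps^{-1/3}.
\]
By \eqref{eq:tail} the terms with $j<J$ add up to $\les J^{1/3}$. The others add
up to at most $\eps^{-1}\sum_{j\ge J}|\gamma_j|^2$. Take $\eps=\kappa/J$ with
$\kappa>0$ sufficiently small. Then $\sum_{j\ge J}|\gamma_j|^2\gtrsim J^{-2/3}$.
Since $|\gamma_j|\le C\|v_j\|$, statement (iii) follows. Only
Lemma~\ref{lem:Coulomb} remains to be proved.

\section{Coulomb Analysis}

This section concerns the unperturbed operator $H$. We write $r=|x|$ and regard
each partial wave as an element of $L^2((0,\infty),dr)$. The operator
$\la x\ra^{-s}\chi\la x\ra^s$ is bounded and commutes with rotations, so it suffices
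to estimate $\la r\ra^{-s}G\la r\ra^{-s}$.

\begin{proof}[Proof of Lemma \ref{lem:Coulomb}]
We begin with (d). The value of $\phi_N(0)$ is classical \cite[\S3]{BS}. The
Laguerre inequality $|e^{-t/2}L^1_{N-1}(t)|\le N$ says that
$|\phi_N|\le\phi_N(0)$. Integrating $(r^2\phi_N')'=-(Zr+E_Nr^2)\phi_N$ twice gives
(d).

Next let $E=-\kappa^2<0$, so that $\nu=Z/2\kappa$. In the variable $X=\log r$, the
operator $r(H-E)r$ on the $\ell$th partial wave is unitarily equivalent to
\[
-\partial_X^2+\kappa^2e^{2X}-Ze^X+(\ell+\tfrac12)^2\quad\text{on }L^2(\R).
\]
The first three terms form the Morse operator \cite{Mo}. Its spectrum consists of
$[0,\infty)$ and the points $-(\nu-j-\frac12)^2$, with $j$ an integer and
$0\le j<\nu-\frac12$. Factoring the difference of squares, we find
\begin{equation}\label{eq:Morse}
\|r^{-1}G(E)r^{-1}\|\le\max\big(4,\ 2/\operatorname{dist}(\nu,\{1,2,\dots\})\big).
\end{equation}
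This proves (a).

Let $E'<E''$ correspond to $\nu=N+\frac13$ and $N+\frac23$, and let
$|\nu(z)-N|=\frac34$. The three points $z,E',E''$ are within $CZ^2N^{-3}$ of each
other and at distance at least $cZ^2N^{-3}$ from the spectrum of $H$. Also
$E''-E'\ge cZ^2N^{-3}$. For $\lambda$ in the spectrum it follows that
\[
\Big|\frac1{\lambda-z}-\frac1{\lambda-E'}\Big|
\le C\Big(\frac1{\lambda-E''}-\frac1{\lambda-E'}\Big).
\]
By the spectral theorem and \eqref{eq:Morse}, $\|r^{-1}G(z)r^{-1}\|\le C$ on the
circle. The only singularity inside is the pole at $\nu=N$, with the stated
residue.

To estimate the residue, recall from \cite[\S3]{BS} that the eigenfunction with
quantum numbers $N,\ell$ has expectation values
\[
\la r^{-2}\ra=\frac{(Z/2)^2}{N^3(\ell+\frac12)},\qquad
\la r^{-3}\ra=\frac{(Z/2)^3}{N^3\ell(\ell+\frac12)(\ell+1)} .
\]
For $\ell\ge1$, H\"older's inequality gives
$\la r^{-2s}\ra\le CZ^{2.9}N^{-3}\la\ell\ra^{-2.8}$. The same bound holds for
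$\ell=0$, as one sees by using $|\phi_N|\le\phi_N(0)$ on $r\le1/Z$ and the value of
$\la r^{-2}\ra$ on $r>1/Z$. This is the required estimate for $\cP_N$. The maximum
principle then bounds $\cQ_N$, proving (b).

The continuity in (c) is the limiting absorption principle at positive energies
\cite{PSS}. For the uniform bounds we use Hostler's representation \cite{Hos} (see
also \cite[6.669.4]{GR}). If $\kappa>Z/2$, the kernel of $G(-\kappa^2)$ on the
$\ell$th partial wave is
\[
\sqrt{rr'}\int_0^\infty e^{Z\sigma/\kappa}e^{-\kappa(r+r')\coth\sigma}\,
I_{2\ell+1}\Big(\frac{2\kappa\sqrt{rr'}}{\sinh\sigma}\Big)
\frac{d\sigma}{\sinh\sigma}.
\]
The integral converges whenever $\re\kappa\ge0$, $\kappa\ne0$ and
$\re(Z/\kappa)<2$. Continue it to $\kappa=-ik$ and substitute
$\lambda=k/\sinh\sigma$. The result is
\begin{equation}\label{eq:Hostler}
G(k^2)=(-i)^{2\ell+1}\int_0^\infty e^{iZ\tau}\,r^{1/2}e^{i\Lambda r}
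\mathcal J_\lambda e^{i\Lambda r}r^{1/2}\,\frac{d\lambda}{\lambda\Lambda},
\end{equation}
where
\[
\Lambda=\sqrt{\lambda^2+k^2},\qquad
\tau=\frac1k\operatorname{arsinh}\frac k\lambda
=\int_\lambda^\infty\frac{d\lambda'}{\lambda'\sqrt{\lambda'^2+k^2}},
\]
and $\mathcal J_\lambda$ has the kernel $\lambda J_{2\ell+1}(2\lambda\sqrt{rr'})$.

The operator $\mathcal J_\lambda$ is a Hankel transform and is unitary. Moreover
$|J_{2\ell+1}(t)|\le\min(1,t)\le t^{0.02}$, which gives a Hilbert--Schmidt bound
for small $\lambda$. Together these show
\begin{equation}\label{eq:Hankel}
\|\la r\ra^{-0.55}\mathcal J_\lambda\la r\ra^{-0.55}\|\le C\min(1,\lambda^{1.02}).
\end{equation}
Since $\Lambda\ge\lambda$, the integral \eqref{eq:Hostler} converges in the weighted
operator norm, uniformly in $k$, $\ell$ and $Z$.

Now increase $k$ by $\eta$, where $0\le\eta\le k$ and $k+\eta\le1$. Then $\Lambda$
changes by at most $\eta$, while $\Lambda^{-1}$ and $\tau$ change by a relative
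amount at most $\eta/k$. The factor $e^{i\Lambda r}$ therefore changes by at most
$2(r\eta)^{0.4}$. The factor $e^{iZ\tau}$ changes by at most
$2(\eta k^{-2}\operatorname{arsinh}\lambda^{-1})^{0.4}$. Because
$s-\frac12-0.4=0.55$, the bound \eqref{eq:Hankel} still applies, and the logarithm
does not affect convergence. The weighted resolvent thus changes by
$O((\eta/k^2)^{0.4})$. Taking $k^2=E$ and
$\eta=\sqrt{E'}-\sqrt E\le(E'-E)/\sqrt E$ gives (c).
\end{proof}

\end{document}
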